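\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amsfonts,amssymb}
\def\reff#1{(\ref{#1})}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\def\psibar{{\bar\psi}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\cD{{\cal D}}
\def\cN{{\cal N}}
\def\cS{{\cal S}}
\def\cT{{\cal T}}

\begin{document}

\title{Nonperturbative field theory for two-dimensional spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Spanning forests of the square lattice, with weight $t$ per tree, are described by a four-fermion theory that is perturbatively an asymptotically free $\sigma$-model. We construct this theory nonperturbatively, at all length scales, for every complex $t$ such that $1/t$ lies outside a fixed half-strip around the positive real axis. For small $t<0$ this proves the conjectured massless phase: the torus partition function has the finite-size behavior of central charge $c=-2$, with a universal logarithmic factor, and the two-point function grows like $(\log|x|)^{2/3}$. We also show that the zeros of the forest polynomial of every square torus lie in the half-strip, and that the perturbation series for the free energy is Borel summable to the exact answer.
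\end{abstract}

\maketitle

Unrooted spanning forests with weight $t$ per tree form a $q\to0$ limit of the Potts model. Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS} wrote their generating polynomial as a non-Gaussian Grassmann integral and identified it, order by order in $t$, with the $OSP(1|2)$ $\sigma$-model. In two dimensions this gives the perturbative renormalization-group (RG) flow $dt/d\log r=(3/2\pi)t^2+\cdots$. They conjectured that negative $t$, down to $-4$ on the square lattice, gives a massless phase with $c=-2$ and spontaneously broken symmetry. This is the $q\to0$ end of Saleur's Berker--Kadanoff phase \cite{Saleur}. It is supported by transfer-matrix and field-theoretic studies \cite{JSS,JS}.

Rigorous work at weak coupling has concerned $t>0$. In two dimensions the trees do not percolate \cite{BCHS}. In dimension at least three, where the four-fermion term is irrelevant, Bauerschmidt, Crawford and Helmuth \cite{BCH} controlled the RG flow and proved symmetry breaking. Exponential decay is known at high temperature for related models \cite{DDF}, and has recently been obtained at all temperatures for the two-dimensional $N$-vector model with $N\ge3$ \cite{ON}. None of these results treats the marginal flow of the forest model in the conjectured massless phase.

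In this Letter we control that flow at all length scales, for all complex $1/t$ outside a half-strip. This proves the conjecture of \cite{CJSSS} for small negative $t$ and determines the logarithmic corrections. It also shows that the perturbation series determines the exact free energy.

The method is the constructive fermionic RG developed for the Gross--Neveu model \cite{GN,Lesniewski,BG}, in a form close to \cite{GMR}. From \cite{BCH} we take the separate treatment of the zero mode, the use of nilpotency to produce gradients, and the idea of fixing the mass by a Ward identity. The new difficulty is that the field is dimensionless, so that interactions of every degree are superficially relevant. We overcome it by showing that a monomial of degree $k$ yields $k-2$ gradients at a cost only exponential in $k$.

The Letter is organized as follows. We state the results and collect the exact identities that we need. We then construct one RG step and study its trajectories, first on $\Z^2$ and then on the torus. Next we locate the forest model among these trajectories and compute its flow. Finally we treat the perturbation series and the correlations.

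\paragraph{Results.}

Let $\Lambda$ be the $M\times M'$ square-lattice torus, with $3\le M\le M'\le\kappa M$. We call it square if $M'=M$. Let $\cN$ be its number of spanning trees and $|x|$ the graph distance from $0$ to $x$. If $k(F)$ is the number of trees in the spanning forest $F$, put
\be
 Z=\sum_F t^{k(F)},\qquad
 \tau_\Lambda(x)=\frac1Z\sum_{F:\,0\leftrightarrow x}t^{k(F)} .
\ee
Let $d(t)$ be the distance from $1/t$ to $[0,\infty)$, and let $\cD=\{t\ne0:\ d(t)>W\}$, where $W$ is a sufficiently large absolute constant. Note that $\cD$ contains $(-1/W,0)$.

We shall construct a holomorphic function $f$ on $\cD$, and for each $t\in\cD$ a running coupling $g(r)$, $r\ge1$, which satisfies, uniformly in $t$,
\be
 |g(r)|\le\frac4{d(t)},\qquad
 \frac1{g(r)}=\frac1t-\frac3{2\pi}\log r+O(\log\log 3r).
 \label{eq.running}
\ee
They have the following three properties.

(A) For all $t\in\cD$ and all $\Lambda$,
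\be
 Z=\cN\,e^{|\Lambda|f(t)}\,g(M)\,\bigl[1+O(|g(M)|)\bigr],
 \label{eq.A}
\ee
with a constant depending only on $\kappa$. In particular, for every square torus, all zeros of $\sum_F w^{|E(F)|}=w^{|\Lambda|}Z(1/w)$ lie within distance $W$ of $[0,\infty)$.

(B) Fix $t\in\cD$. On square tori, $\tau_\Lambda(x)$ and all correlation functions of the fermion field converge as $M\to\infty$. Moreover, as $|x|\to\infty$, uniformly in $M$,
\be
 \tau_\Lambda(x)=B(t)\Bigl(-\frac{3t}{2\pi}\log|x|\Bigr)^{2/3}
 \Bigl[1+O_t\Bigl(\frac{\log\log|x|}{\log|x|}\Bigr)\Bigr],
 \label{eq.B}
\ee
with the principal branch and $B(t)=1+O(1/d(t))\ne0$.

(C) There are real numbers $a_1=1/8,a_2,a_3,\ldots$ such that
\be
 \Bigl|f(t)-\sum_{1\le i<k}a_it^i\Bigr|\le C^k\,k!\,|t|^k
 \qquad(k\ge1,\ t\in\cD),
 \label{eq.C}
\ee
and $f$ is the Borel sum of this series throughout $\cD$. The bound \reff{eq.C} also holds for small $t>0$, with $f(t)=\lim M^{-2}\log(Z/\cN)$ along square tori.

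To read off the central charge, take $M'=\kappa M$ and $M\to\infty$. It is known \cite{DD} that $\cN\sim\kappa\,\eta(i\kappa)^4e^{4{\sf G}|\Lambda|/\pi}$, where $\sf G$ is Catalan's constant and $\eta$ is Dedekind's function. Hence, for every $t\in\cD$,
\be
 Z\,e^{-|\Lambda|(4{\sf G}/\pi+f(t))}\;\sim\;
 -\frac{2\pi}{3\log M}\;\kappa\,\eta(i\kappa)^4 .
 \label{eq.cft}
\ee
The right side does not depend on $t$, and at large $\kappa$ we have $\eta(i\kappa)^4\sim e^{\pi c\kappa/6}$ with $c=-2$. Formula \reff{eq.B} shows long-range order. Its exponent is the value at $N=-1$ of the perturbative $N$-vector exponent $(N-1)/(N-2)$ \cite{Polyakov}. Order-by-order infrared finiteness for the $N$-vector model goes back to \cite{Elitzur}.

\paragraph{Exact Identities.}

Let $\Delta\ge0$ be the Laplacian matrix and $n_x=\psibar_x\psi_x$. We add a mass $h$ and put
\[
 V_0=(t+h)\sum_xn_x-t\sum_{\av{xy}}n_xn_y .
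\]
The formula of \cite{CJSSS} and its two-point version \cite{CSS,BCH} read
\be
 Z(t,h):=\int e^{\psibar\Delta\psi+V_0}=\sum_F\prod_{T}(t+h|T|),\qquad
 \int\psibar_x\psi_y\,e^{\psibar\Delta\psi+V_0}
 =\sum_{F:\,x\leftrightarrow y}\ \prod_{T\not\ni x}(t+h|T|),
 \label{eq.forest}
\ee
where $T$ runs over the trees of $F$ and $|T|$ counts vertices. At $h=0$ they give $\tau_\Lambda(x)=t\av{\psibar_0\psi_x}$ and $\av{n_0}=1/t$.

Fix a large integer $L$, and put $\ell_j=L^j$ and $\chi_j=e^{-(\ell_j^2-1)\Delta}$. Let $\theta$ be a constant Grassmann field. Let $\zeta$ be Gaussian, with covariance $\chi_j/\Delta$ on the nonzero modes and no zero mode. For a polynomial $H$ in the fields, write the mean of $H(\theta+\zeta)$ as
\[
 J_j(H)+I_j(H)\,\bar\theta\theta+\hbox{odd terms}.
\]
Then $\int e^{\psibar\Delta\psi}H=\cN I_0(H)$; the normalization follows by taking $H=n_0$. Since $\sum_T|T|=|\Lambda|$, \reff{eq.forest} gives
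\[
 t\,\partial_hZ+h\sum_{x,y}\int\psibar_x\psi_y\,e^{\psibar\Delta\psi+V_0}=|\Lambda|Z .
\]
As $\sum_x\zeta_x=0$, this is the Ward identity
\be
 t\,\partial_hI_0(e^{V_0})+h|\Lambda|^2J_0(e^{V_0})=|\Lambda|\,I_0(e^{V_0}).
 \label{eq.ward}
\ee

For small complex $z$ put
\be
 \Gamma=\frac{\chi_j-\chi_{j+1}}\Delta+\frac{z\chi_j(1-\chi_j)}{\Delta(1+z\chi_j)},
\ee
defined at the zero mode by continuity. Let $\E H(\psi)$ be the mean of $H((1+z)^{-1/2}(\psi+\zeta))$ when $\zeta$ has covariance $\Gamma$. A factor $e^{z\psibar\Delta\psi}$ changes the covariance $\chi_j/\Delta$ into $(1+z)^{-1}(\chi_{j+1}/\Delta+\Gamma)$. Therefore
\be
\begin{split}
 I_j(e^{z\psibar\Delta\psi}H)&=\det(1+z\chi_j)\,I_{j+1}(\E H),\\
 J_j(e^{z\psibar\Delta\psi}H)&=\det(1+z\chi_j)\,(1+z)^{-1}(J_{j+1}-\sigma_jI_{j+1})(\E H).
\end{split}
\label{eq.step}
\ee
Here $\sigma_j=\hat\Gamma(0)/|\Lambda|=O(\ell_j^2/|\Lambda|)$ removes the zero mode of $\Gamma$. In the first line, the rescaling of $\theta$ supplies the zero-mode factor of the determinant.

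\paragraph{One Renormalization Step.}

Constants $C,c>0$ may depend on $L$, but not on $j$, $t$ or $\Lambda$. The constant $C_0$ is independent of $L$ as well. Write $\ell=\ell_j$, and assume $\ell\le M$ whenever a torus is involved.

A {\em symbol}\/ is an expression $D_{e_1}\cdots D_{e_a}\psi_x$ or $D_{e_1}\cdots D_{e_a}\psibar_x$, where $0\le a\le3$, $x\in\Z^2$, and the $e_i$ are among the four unit vectors. We treat the symbols as independent Grassmann generators. A {\em kernel}\/ is a series $O=\sum_mO_m\,m$ of monomials in them. Let $T(m)$ be the least number of edges in a connected subgraph of $\Z^2$ containing $0$ and the sites of $m$. With $\rho$ to be chosen below, define
\be
 \|O\|_j=\sum_m|O_m|\,\rho^{\deg m}e^{T(m)/\ell},\qquad
 \|O\|_j'=\sum_m|O_m|\,(\rho/8)^{\deg m}e^{T(m)/2\ell}.
\ee
We drop the index $j$ when it is clear.

A kernel is evaluated on $\Lambda$ at scale $j$ by putting $D_e=\ell\nabla_e$, where $\nabla_e\psi_x=\psi_{x+e}-\psi_x$. Let $O(x)$ denote the translate of $O$ by $x$, and put $[O]_j=\ell^{-2}\sum_{x\in\Lambda}O(x)$. The three basic kernels are
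\be
 n=\psibar_0\psi_0,\qquad p=\tfrac12\sum_eD_e\psibar_0\,D_e\psi_0,\qquad q=np .
\ee
At every scale $[p]_j=\psibar\Delta\psi$ and, by nilpotency, $[q]_j=\sum_{\av{xy}}n_xn_y$.

We first bound $\Gamma$. The quotients by $\Delta$ are integrals of $e^{-s\Delta}$ over $s$. Hence $|\hat\Gamma({\bf k})|\le C\ell^2e^{-c\ell^2|{\rm Re}\,{\bf k}|^2}$ on the Brillouin zone, also when each component of $\bf k$ is shifted by up to $\pm2i/\ell$. Shifting contours shows that on $\Z^2$ the covariance of symbols at $x$ and $y$ is at most $Ce^{-2|x-y|/\ell}$ in modulus. The Fourier representation also writes each such covariance, on $\Z^2$ or on $\Lambda$, as a scalar product of two vectors of norm at most a constant $\gamma\ge1$.

At the last scale $N$, defined by $\ell_N\le M<\ell_{N+1}$, we need the same representation for $\chi_N/\Delta$ with zero-mode variance $0$ or $1$. The vectors are again uniformly bounded, except that for undifferentiated symbols the bound depends on $\kappa$. We enlarge $\gamma$ to cover differentiated symbols on all tori and all symbols on square tori. We then set $\rho=16\gamma$.

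Let $v$ be a neutral kernel, that is, one with equally many $\psi$ and $\psibar$ in each monomial, and let $V=[v]_j$. Expand in truncated expectations,
\be
 \cT O:=\frac{\E(Oe^V)}{\E e^V}=\sum_{l\ge0}\frac1{l!}\,\E^{\rm T}(O;\underbrace{V;\ldots;V}_{l}),
 \label{eq.T}
\ee
and split each symbol into an external part and a $\zeta$ part.

We use the tree--determinant formula \cite{Lesniewski,GMR}. It expresses the truncated expectation of $l+1$ monomials in $\zeta$ as a signed sum over the ways of contracting $l$ pairs of fields so as to join the monomials into a tree. Each term is the product of the $l$ covariances and an average of $\det(s_{ab}\Gamma_{ab})$, where $a,b$ index the uncontracted fields. Here $s_{ab}$ is the scalar product of unit vectors attached to the monomials containing $a$ and $b$, and the average is over a probability measure depending only on the tree. By Gram's inequality the determinant costs at most $\gamma$ per field.

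The torus covariance is the $\Z^2$ covariance summed over periods. Using this on the tree lines turns the sums over the positions of the $v$'s into sums over $\Z^2$. Thus \reff{eq.T} defines a kernel $\cT^\Lambda O$, in which $\Lambda$ enters only through the determinants. Using the $\Z^2$ covariance there too defines $\cT^\infty O$. Put $\omega_j=e^{-M/4\ell_j}$. We claim that, when $|z|$ and $\|v\|$ are below a fixed small constant, both operators are holomorphic in $(z,v)$ and
\be
 \|\cT O\|'\le2\|O\|,\qquad
 \|(\cT^\Lambda-\cT^\infty)O\|'\le C\omega_j\|O\| .
 \label{eq.Tbound}
\ee

To see this, let the length $\cal L$ of a term be the sum of the $T(m_i)$ of its monomials and the lengths of its tree lines. The resulting monomial has $T\le\cal L$. We bound the sum with the weights $e^{{\cal L}/\ell}$, $\rho/8$ per external symbol, and $2\gamma=\rho/8$ per field in a determinant. Each position sum costs $C\ell^{-2}\sum_xe^{-|x|/\ell}\le C$. For $l\ge1$ there are $(l-1)!/\prod(d_i-1)!$ trees with coordination numbers $d_i$, and $\sum d_i=2l$. A monomial of degree $k$ offers at most $k!/(k-d)!$ choices of fields for its $d$ lines, and
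\[
 \sum_d d\binom kd(\rho/4)^{k-d}(\rho/8)^d\le(\rho/2)^k .
\]
The rescaling by $(1+z)^{-1/2}$ costs at most $2^k$. So the $l$th term is at most $\|O\|(C\|v\|)^l$, which is also true for $l=0$. This proves holomorphy and the first bound.

For the second bound, terms with ${\cal L}>M/2$ gain $\omega_j$ from the unused half of the exponential weight. In the other terms, the entries of the two determinants differ by at most $Ce^{-M/\ell}$. Interpolate linearly between the covariances, which preserves the Gram bound. Two $r\times r$ determinants then differ by at most $Cr^2\gamma^{2r-2}e^{-M/\ell}\le C(2\gamma)^{2r}\omega_j$. This proves \reff{eq.Tbound}.

The same expansion with two distinguished kernels gives, on $\Lambda$,
\be
 \cT\bigl(O\,O'(x)\bigr)=(\cT O)\,(\cT O')(x)+\cT_x(O;O'),\qquad
 \|\cT_x(O;O')\|'\le Ce^{-|x|/2\ell}\|O\|\,\|O'\| .
 \label{eq.pair}
\ee
Indeed, every term of $\cT_x$ has ${\cal L}\ge|x|$. The line that enters $O'$ from the side of $O$ has no factor $\ell^{-2}$, but it is summed only over a coset of the period lattice, which again costs $C$.

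Differentiating $\log\E e^{sV}$ in $s$ gives
\be
 \E e^V=\exp\,[K^\Lambda(v)]_j,\qquad K(v)=\int_0^1\cT_{sv}\,v\;ds,
 \label{eq.K}
\ee
where the subscript indicates the interaction. For small $v$, the map $K$ has Lipschitz constant at most $3$ from $\|\cdot\|$ to $\|\cdot\|'$.

We next change scale. We claim that there is a linear map $\cS$ such that $\cS O$ at scale $j+1$ has the same value as $O$ at scale $j$, the only undifferentiated symbols in $\cS O$ are $\psi_0$ and $\psibar_0$, and
\be
 \|\cS O\|_{j+1}\le C_0\|O\|_j',\qquad
 \|\Pi\cS O\|_{j+1}\le\frac{C_0}L\|O\|_j' .
 \label{eq.S}
\ee
Here $\Pi$ retains the monomials that contain a derivative.

Take a monomial $m$ of degree $k$, and walk from $0$ around a minimal tree for it, in $2T(m)$ steps. Let $x_1,\ldots,x_r$ be the sites of its undifferentiated $\psi$'s in order of first visit, and put $x_0=0$. By nilpotency,
\be
 \psi_{x_1}\cdots\psi_{x_r}=\bigl(\psi_0+(\psi_{x_1}-\psi_0)\bigr)\prod_{i=2}^r(\psi_{x_i}-\psi_{x_{i-1}}).
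\ee
The $i$th difference is a sum of $l_i$ terms $\ell^{-1}D_e\psi$ along the walk, with $\sum l_i\le2T(m)$. The coefficients therefore sum to at most $\prod(1+l_i/\ell)\le16^re^{T(m)/8\ell}$. Treat the $\psibar$'s in the same way. Every resulting monomial lives on the same tree and has $a\ge k-2$ derivatives, each of which gives $1/L$ on passing to scale $j+1$. For $L\ge128$, the terms with at least $a$ derivatives thus have norm at most
\be
 128^kL^{-a}\|m\|_j' .
 \label{eq.pauli}
\ee
This proves \reff{eq.S}. Note that $\cS$ fixes $1$, $\psi_0$, $\psibar_0$ and $n$.

Call a kernel {\em symmetric}\/ if it is neutral and invariant under the eight symmetries of the square. For symmetric $K$ we claim a finer decomposition, linear in $K$:
\be
 [K]_j=[\varphi]_j+[\nu n+zp+uq+R]_{j+1},\qquad
 \|R\|_{j+1}\le\frac{C_0}L\|K\|_j' .
 \label{eq.trim}
\ee
Here $\varphi,\nu,z,u$ are numbers bounded by $C\|K\|_j'$. The kernel $R$ is symmetric, with at most four undifferentiated symbols per monomial.

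Passing from $[\,\cdot\,]_j$ to $[\,\cdot\,]_{j+1}$ costs $L^2$, so we must gain three derivatives. In degrees $k\ge6$, \reff{eq.pauli} does this. In degrees $2$ and $4$, as long as a monomial has fewer than three derivatives, replace a symbol at $x\ne0$ by the same symbol at $0$ plus a sum of its gradients along the tree. This stops after boundedly many steps. It costs an absolute constant times $(1+T(m)/\ell)^3$, which the exponential weights absorb.

There remain monomials at the origin with at most two derivatives. We average over the symmetries of the square, which leaves $K$ unchanged. After summation by parts, the quadratic monomials are $n$, $\psibar\nabla_e\psi$ and $\psibar\nabla_e\nabla_{e'}\psi$. By nilpotency, the quartic ones are $n\nabla_e\psibar\,\nabla_{e'}\psi$. Now use
\[
 \nabla_e+\nabla_{-e}=-\nabla_e\nabla_{-e},\qquad \sum_e\nabla_e=-\Delta .
\]
If $e'\perp e$, averaging over $e'\to-e'$ produces a third derivative. The cases $e'=e$ and $e'=-e$ are negatives of each other, up to a term with three derivatives. The averages of $\psibar\nabla_e\psi$, $\psibar\nabla_e\nabla_{-e}\psi$ and $n\nabla_e\psibar\,\nabla_e\psi$, summed over the lattice, are multiples of $[p]$, $[p]$ and $[q]$. This proves \reff{eq.trim}. We now fix $L\ge\max(128,100C_0)$.

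\paragraph{Tuned Trajectories.}

A state at scale $j$ is $X=(\nu,z,u,R)$ with $R$ symmetric. We write $v^\circ=\nu n+uq+R$ and $v=v^\circ+zp$. The next state, and a constant $\varphi_j$, are obtained by decomposing $K^\infty(v^\circ)$ as follows. Let $\E_0$ be the Gaussian convolution on $\Z^2$ at $z=0$. Wick's theorem gives, up to constants,
\be
 \E_0n=n,\qquad [\E_0q]_j=[q+\Gamma(e)\,p+\ell^2(\Delta\Gamma)(0)\,n]_j .
\ee
We use this for the part $\E_0(\nu n+uq)$. To the rest of $K^\infty(v^\circ)$, which is $\E_0R+O(|X|^2)$, we apply \reff{eq.trim}.

The resulting maps $X_j\mapsto X_{j+1}$ are holomorphic and uniformly bounded on a fixed ball, are real on real states, and fix $0$. Their linear parts are
\be
 \nu'=L^2\nu+\ell_{j+1}^2(\Delta\Gamma)(0)\,u+\cdots,\quad
 z'=\alpha_{j+1}u+\cdots,\quad u'=u+\cdots,\quad \|R'\|\le\tfrac14\|R\| .
\ee
The dots are bounded linear functions of $R$, and $\alpha_{j+1}=\Gamma(e)$ at $z=0$. Put $\alpha_0=0$. Then
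\be
 \sum_{i\le j}\alpha_i=\int_0^{\ell_j^2-1}e^{-s\Delta}(0,e)\,ds=\frac1{2\pi}\log\ell_j+O(1).
 \label{eq.alpha}
\ee

We now choose better coordinates. Put $y=(z-\alpha_ju,R)$. At linear order $y'={\sf A}_jy$ depends only on $R$, so $\|{\sf A}_j\|\le1/2$ if the first component of $y$ has a small enough weight in the norm. Iterating the linear maps from scale $j$, let $g=-\lim_iu_i$ and $\mu=\lim_iL^{-2(i-j)}\nu_i$. This is a uniformly bounded triangular change of coordinates, after which $g'=g$ and $\mu'=L^2\mu$ at linear order.

Let $\mu_j^{(2)}$ and $y_j^{(2)}$ be the coefficients of $g^2$ in $\mu'$ and $y'$. Take the bounded solutions of
\[
 \mu^*_{j+1}=L^2\mu_j^*+\mu_j^{(2)},\qquad y^*_{j+1}={\sf A}_jy_j^*+y_j^{(2)},\qquad y_0^*=0,
\]
and replace $\mu,y$ by $\mu-\mu_j^*g^2$ and $y-y_j^*g^2$. With $|X|=\max(|\mu|,|g|,\|y\|)$ we obtain
\be
\begin{split}
 |\mu'-L^2\mu|,\ \|y'-{\sf A}_jy\|&\le C_1\bigl(|g|^3+|X|(|\mu|+\|y\|)\bigr),\\
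 |g'-g-b_jg^2-c_jg^3|&\le C_1\bigl(|g|^4+|X|(|\mu|+\|y\|)\bigr),
\end{split}
\label{eq.flow}
\ee
where $b_j,c_j$ are real and bounded. The interaction $V_0$ is the state $(t+h,0,-t,0)$. It has $g_0=t$ and $y_0=0$, and $\mu_0-h$ depends only on $t$.

Let $\epsilon$ be small in terms of the constants in our estimates. Call a trajectory {\em tuned}\/ up to $N$ if $0<|g_j|\le\epsilon$ and $|\mu_j|,\|y_j\|\le8C_1|g_j|^3$ for $j\le N$. These bounds imply
\be
 |g_{j+1}-g_j-b_jg_j^2-c_jg_j^3|\le C_2|g_j|^4,\qquad C_2=C_1(1+16C_1).
 \label{eq.scalar}
\ee
Call $(t,N)$ {\em admissible}\/ if $t\ne0$ and every sequence that starts at $t$, and obeys \reff{eq.scalar} as long as $|g_j|\le\epsilon$, has $|g_j|\le\epsilon$ for all $j\le N$. Since $1/g_{j+1}-1/g_j$ is bounded, this holds when $|t|\le c/(N+1)$, and then $|t|/2\le|g_j|\le2|t|$.

For admissible $(t,N)$ there is a mass $h=h_N$ whose trajectory is tuned up to $N$. To prove this, take complex numbers $\xi_0,\ldots,\xi_N$ of modulus at most $8C_1$. Run the recursion for $(g,y)$, resetting $\mu_j=\xi_jg_j^3$ at each step. The tuned bounds propagate, because $\|y_{j+1}\|\le6C_1|g_j|^3$. Let $L^2\mu_j+\Xi_j$ be the value of $\mu_{j+1}$ before resetting, so that $|\Xi_j|\le2C_1|g_j|^3$. The map
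\[
 \xi_j\mapsto\frac{\mu_{j+1}-\Xi_j}{L^2g_j^3}\quad(j<N),\qquad \xi_N\mapsto0
\]
is continuous and sends the polydisc into itself. By Brouwer's theorem it has a fixed point, and there the resetting changes nothing.

\paragraph{Return to the Torus.}

Call a trajectory {\em regular}\/ up to $N$ if $0<|g_j|\le2\epsilon$ and $|\mu_j|,\|y_j\|\le|g_j|^2$ for $j\le N$. Tuned trajectories are regular. On a regular trajectory,
\be
 g_{j+1}=g_j+b_jg_j^2+O(|g_j|^3),\quad
 X_j=g_jX_j^{(1)}+O(|g_j|^2),\quad
 z_j=-\alpha_jg_j+O(|g_j|^2),
 \label{eq.regular}
\ee
where $X_j^{(1)}$ is bounded and independent of the trajectory.

Fix such a trajectory and a torus whose last scale is $N$. The effective interaction on the torus is $V_j=[v_j+\delta_j]_j$, where $\delta_0=0$ and
\be
 \delta_{j+1}=L^2\cS\bigl(K^\Lambda(v_j^\circ+\delta_j)-K^\infty(v_j^\circ)\bigr),\qquad
 \|\delta_{j+1}\|\le3C_0L^2\|\delta_j\|+C\omega_j|X_j| .
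 \label{eq.delta}
\ee
Indeed, put $Y_j=\prod_{i<j}(1+z_i)$ and $E_N=\sum_{j<N}\bigl([\varphi_j]_j+\log\det(1+z_j\chi_j)\bigr)$. Then \reff{eq.step} and \reff{eq.K} give
\be
 I_0(e^{V_0})=e^{E_N}I_N(e^{V_N}),\qquad
 J_0(e^{V_0})=e^{E_N}Y_N^{-1}(J_N-\sigma I_N)(e^{V_N}),
 \label{eq.IJ}
\ee
with $\sigma=\sum_{j<N}\sigma_jY_N/Y_{j+1}=O(1)$.

Since $\omega_i=\omega_j^{L^{j-i}}$ and $\omega_j\le e^{-1/4}$, for each $C$ there is a $C'$ such that
\be
 \sum_{i\le j}C^{j-i}\omega_i\le C'\omega_j\qquad(j\le N).
 \label{eq.omega}
\ee
Hence $\|\delta_j\|\le C\omega_j|g_j|$, so all the interactions are small enough for \reff{eq.Tbound}. By Cauchy's estimate, the map $(X_j,\delta_j)\mapsto\delta_{j+1}$ differs from its linear part by $O(\omega_j|g_j|^2)$, and the linear part also obeys \reff{eq.delta}. With \reff{eq.regular} and \reff{eq.omega} it follows that $v_N+\delta_N=g_Nv^{(1)}+O(|g_N|^2)$, where $v^{(1)}$ depends only on $\Lambda$.

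The last integration needs only Gram's inequality. Note that $J_N$ and $J_N+I_N$ are the Gaussian means with zero-mode variance $0$ and $1$, and that $|\Lambda|\le\kappa L^2\ell_N^2$. On square tori we therefore have
\be
 |J_N(OV_N^l)|,\ |I_N(OV_N^l)|\le2\|O\|\,\bigl(C\|v_N+\delta_N\|\bigr)^l .
 \label{eq.top}
\ee
For $O=1$ this holds on all tori, with $C$ depending on $\kappa$, because each monomial of $v_N+\delta_N$ has at most four undifferentiated symbols. Consequently
\be
 J_N(e^{V_N})=1+O_\kappa(|g_N|),\qquad I_N(e^{V_N})=\iota_\Lambda g_N+O_\kappa(|g_N|^2),
 \label{eq.top2}
\ee
where the number $\iota_\Lambda$ is independent of the trajectory.

Finally, put
\[
 f_j=\varphi_j+\ell_j^2\int\log\bigl(1+z_j\hat\chi_j({\bf k})\bigr)\frac{d^2{\bf k}}{(2\pi)^2}=O(|g_j|).
\]
Poisson summation and the contour shift used above show that the $j$th term of $E_N$ is $|\Lambda|\ell_j^{-2}f_j+O_\kappa(\omega_j|g_j|)$. Thus
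\be
 E_N=|\Lambda|\sum_{j<N}\ell_j^{-2}f_j+O_\kappa(|g_N|).
 \label{eq.E}
\ee

\paragraph{Flow of the Forest Model.}

We now show that the forest model needs no tuning. Let $(t,N)$ be admissible, $N\ge1$, and take the square torus with $M=\ell_N$. Keep the trajectory of $h_N$ fixed, and describe nearby masses by starting \reff{eq.delta} from $\delta_0=(h-h_N)n$. For $|h-h_N|\le\epsilon(3C_0L^2)^{-N}$ all the $\delta_j$ are $O(\epsilon)$. So \reff{eq.IJ} and \reff{eq.top} still hold, with $E_N$, $Y_N$ and $\sigma$ independent of $h$. The Ward identity \reff{eq.ward} becomes
\be
 t\,\partial_hI_N+hM^4Y_N^{-1}(J_N-\sigma I_N)=M^2I_N ,
\ee
all evaluated on $e^{V_N}$. At $h=h_N$ we have $|J_N-\sigma I_N|\ge1/2$, $|I_N|\le C$ and $|Y_N|\le2^N$. Cauchy's estimate gives $|\partial_hI_N|\le C(3C_0L^2)^N$. Therefore
\be
 |h_N|\le C\,(6C_0/L^2)^N .
 \label{eq.hN}
\ee

Call the trajectory with $h=0$ {\em physical}. Near the origin the RG maps have Lipschitz constant at most $2L^2$. By \reff{eq.hN}, the physical trajectory stays within $C2^{-N}$ of the tuned one for $j\le N/2$. For small $t$ we may take $N$ of order $1/|t|$, and then $C2^{-N}\le|t|^3$. Hence there is a constant $c_*>0$ such that
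\be
 \hbox{the physical trajectory is regular up to $j+1$ whenever } 0<|t|\le r_j:=\frac{c_*}{j+1}.
 \label{eq.disc}
\ee
We can thus let $t\to0$ on a fixed torus. Since $Z=\cN t+O(t^2)$, we find $\iota_\Lambda=1$.

The next order in $t$ determines the beta function. Let $G$ be the Green function of the square torus, without its zero mode. By \reff{eq.forest}, $Z=t\int n_0\,e^{\psibar\Delta\psi+V_0}$. The factor $n_0$ grounds the field at the origin, giving the covariance $G^0_{xy}=({\sf R}_x+{\sf R}_y-{\sf R}_{x-y})/2$, where ${\sf R}_x=2(G(0)-G(x))$. Across an edge, ${\sf R}_e=(1-M^{-2})/2$. The coefficient of $t$ in $Z/(\cN t)$ is the Liu--Chow expression \cite{LC}
\be
\begin{split}
 \sum_xG^0_{xx}-\sum_{\av{xy}}\bigl(G^0_{xx}G^0_{yy}-(G^0_{xy})^2\bigr)
 &=(1-2{\sf R}_e)\sum_x{\sf R}_x+\frac14\sum_{\av{xy}}({\sf R}_x-{\sf R}_y)^2+\frac{M^2{\sf R}_e^2}2\\
 &=2G(0)+G(0)+\frac{M^2{\sf R}_e^2}2
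 \;=\;\frac{M^2}8+\frac3{2\pi}\log M+O(1).
\end{split}
\ee
For $M=\ell_N$, formulae \reff{eq.IJ}, \reff{eq.top2} and \reff{eq.E} give the same coefficient as
\[
 M^2\sum_{j\ge0}\ell_j^{-2}f_j'(0)+\sum_{j<N}b_j+O(1),
\]
uniformly in $N$. As the $b_j$ are bounded, comparison yields
\be
 \sum_{j\ge0}\ell_j^{-2}f_j'(0)=\frac18,\qquad
 \sum_{j<N}b_j=\frac3{2\pi}\log\ell_N+O(1).
 \label{eq.b}
\ee

Now let $t\in\cD$ and $d=d(t)$. For any sequence obeying \reff{eq.scalar}, the inverse coupling $w_j=1/g_j$ satisfies
\be
 w_{j+1}=w_j-b_j+\frac{b_j^2-c_j}{w_j}+O(|w_j|^{-2}).
 \label{eq.w}
\ee
We claim that $w_j$ stays at distance at least $d/4$ from $[0,\infty)$.

Suppose this is true before step $j$. For large $W$, \reff{eq.b} and \reff{eq.w} give ${\rm Re}(w_i-w_{i'})\ge c(i'-i)-C$ for $i<i'\le j$. So each unit interval contains boundedly many of the ${\rm Re}\,w_i$, and
\be
 \sum_{i<j}|g_i|^2\le C/d,\qquad \sum_{i<j}|g_i|\le C\log(2+j).
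 \label{eq.sums}
\ee
Either ${\rm Re}\,w_0\le-d/2$ or $|{\rm Im}\,w_0|\ge d/2$. In the first case ${\rm Re}\,w_j\le-d/2+C\le-d/4$. In the second case we use that $b_i$ and $c_i$ are real, so that
\[
 |{\rm Im}(w_{i+1}-w_i)|\le C|g_i|^2\,(1+|{\rm Im}\,w_i|).
\]
Hence $1+|{\rm Im}\,w_j|\ge(1+d/2)(1-C/d)\ge1+d/4$. This proves the claim.

Taking $W\ge4/\epsilon$, we see that $(t,N)$ is admissible for every $N$. By \reff{eq.hN}, $h_N\to0$. By continuity, {\em the physical trajectory is tuned at all scales}. Define
\be
 g(r)=g_j\quad(\ell_j\le r<\ell_{j+1}),\qquad f(t)=\sum_{j\ge0}\ell_j^{-2}f_j(t).
\ee
The series converges uniformly, so $f$ is holomorphic on $\cD$. Summing \reff{eq.w} and using \reff{eq.sums} gives \reff{eq.running}. The terms $j\ge N$ contribute $O_\kappa(|g_N|)$ to $|\Lambda|f$. So \reff{eq.IJ}, \reff{eq.top2} and \reff{eq.E} give \reff{eq.A}, and (A) is proved.

\paragraph{Borel Summation.}

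By \reff{eq.disc}, $f_j$ is holomorphic and uniformly bounded on the union of $\cD$ and the disc $|t|<r_j$. Its Taylor remainder of order $k$ is at most $C(2|t|/r_j)^k$ on this set. For $|t|\le r_j/2$ this follows by summing the tail of the series. For larger $|t|$ it follows by bounding $f_j$ and the Taylor polynomial separately. Since
\[
 \sum_jL^{-2j}(j+1)^k\le C^kk!,
\]
summation over $j$ gives \reff{eq.C}. The value $a_1=1/8$ is in \reff{eq.b}.

The Nevanlinna--Sokal theorem \cite{Sokal} states that a function holomorphic in ${\rm Re}(1/s)>W$, with remainder bounds of the form \reff{eq.C} there, equals the Borel sum of its series in that region. Apply it with $s=e^{-i\phi}t$ and $\pi/2\le\phi\le3\pi/2$. The union of the corresponding regions is exactly $\cD$.

For small $t>0$, let $N$ be the first index with $r_N\le t$, and take the square torus with $M=\ell_N\ge e^{c/t}$. By \reff{eq.disc} the torus formulae apply, so
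\[
 M^{-2}\log(Z/\cN)=\sum_{j<N}\ell_j^{-2}f_j(t)+O(e^{-c/t}).
\]
Deleting an edge from a graph divides $Z$ by a factor between $1$ and $1+1/t$. Cutting large tori into $M\times M$ boxes therefore shows that $M^{-2}\log Z$ has a limit and is within $O(M^{-1}\log(1/t))$ of it. By \cite{DD}, $M^{-2}\log\cN$ is within $O(M^{-2})$ of its limit. The remainder estimate above stays valid if $f_j(t)$ is replaced by $0$ for $j\ge N$. Since $e^{-c/t}\le C^kk!\,t^k$, this completes the proof of (C).

\paragraph{Correlation Functions.}

Let $t\in\cD$, let $\Lambda$ be square, and put $\av O_j=I_j(Oe^{V_j})/I_j(e^{V_j})$. By \reff{eq.step},
\[
 \av O_j=\av{U_j^\Lambda O}_{j+1},\qquad U_j^\Lambda=\cS\cT^\Lambda,
\]
where the interaction is $v_j^\circ+\delta_j$. Let $U_j^\infty=\cS\cT^\infty$, with interaction $v_j^\circ$. If $O$ has constant term $O_\emptyset$, put
\[
 \tn O=|O_\emptyset|+\|O-O_\emptyset\|_j/|g_j| .
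\]
Both maps $U_j$ fix the constants. By \reff{eq.Tbound} and \reff{eq.S}, they are uniformly bounded in this norm, they differ by $O(\omega_j)$, and $\|\Pi U_jO\|\le\|O\|/8$.

Let $O$ be one of $\psibar_0$, $\psi_0$, $n$. Gaussian convolution changes $O$ only by a constant. Holomorphy in $(z,v)$ and \reff{eq.Tbound} therefore give
\[
 \tn{U_jO-O}\le C,\qquad \tn{(U_j^\Lambda-U_j^\infty)O}\le C\omega_j .
\]
Let $O_j^\infty$ and $O_j^\Lambda$ be the images of $O$ after $j$ steps. By charge conservation, their parts without derivatives are combinations of $1$ and $O$. Induction on $j$, using the factor $1/8$ and \reff{eq.omega}, yields
\be
 O_j^\infty={\rm const}+\lambda_j(O+\Omega_j),\quad
 \Omega_j=\Pi\Omega_j,\quad\|\Omega_j\|\le C|g_j|,\quad
 \tn{O_j^\Lambda-O_j^\infty}\le C|\lambda_j|\omega_j ,
 \label{eq.obs}
\ee
with $\lambda_0=1$ and $\lambda_{j+1}/\lambda_j=1+O(|g_j|)$. The constant is absent for $\psibar_0$ and $\psi_0$.

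Let $\Theta_j$ be the norm of $\av\cdot_j$ with respect to $\tn\cdot$. Apply \reff{eq.obs} to $n$, and use the exact identity $\av n_0=1/t$. We get
\be
 \av{n+\Omega_j}_j=\beta_j+O(\omega_j\Theta_j),
 \label{eq.beta}
\ee
where $\beta_j$ {\em does not depend on the torus}. At the last scale, \reff{eq.top} and \reff{eq.top2} give $\Theta_N\le C$ and $\av n_N=1/g_N+O(1)$. Choosing the torus of side $\ell_j$, we find $\beta_j=1/g_j+O(1)$ for $j\ge1$. Also $\beta_0=1/t$.

Return to an arbitrary square torus. Suppose that $O$ has no constant term and $\|O\|\le|g_j|$. Then $U_jO$ consists of $O(|g_j|)$ multiples of $1,\psi_0,\psibar_0,n$ and a part with derivatives of norm at most $|g_j|/8$. With \reff{eq.beta} this gives $\Theta_j\le C+\Theta_{j+1}/2$. Hence
\be
 \Theta_j\le C,\qquad \av n_j=1/g_j+O(1)\qquad(j\le N).
 \label{eq.n}
\ee
The same argument applies to the difference of the functionals on two square tori, in which $\beta_j$ cancels. With $N$ and $\omega_j$ referring to the smaller torus, its norm obeys $\Theta_j'\le C\omega_{j+1}+\Theta'_{j+1}/2$ and $\Theta'_N\le C$. So $\Theta_0'\le C2^{-N}$, and the infinite-volume limit exists.

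Now let $\ell_j\le|x|<\ell_{j+1}$, and let $Q_j$ be the product of the factors $\lambda_j$ for $\psibar_0$ and $\psi_0$. We carry $\psibar_0\psi_x$ to scale $j$ by \reff{eq.pair}. The truncated term created at step $i<j$ has $\tn\cdot$ at most $C|Q_i|e^{-|x|/2\ell_i}$. This follows from \reff{eq.obs}, since $\cT_x(\psibar_0;\psi_0)$ is a constant when $v=0$. As in \reff{eq.omega}, these terms contribute at most $C|Q_j|$ in total at scale $j$. At that scale, translation by $x$ changes norms by at most a factor $e^L$. Therefore
\be
 \av{\psibar_0\psi_x}_0=Q_j\bigl(\av{\psibar_0\psi_x}_j+O(1)\bigr).
\ee

At each scale $i\ge j$, the difference $O=\psibar_0(\psi_x-\psi_0)$ is represented by a sum of gradients of norm at most $CL^{j-i}$. Gaussian convolution changes it only by a constant, so $\av O_i-\av O_{i+1}=O(L^{j-i})$ by \reff{eq.Tbound} and \reff{eq.n}. Also $I_N(O)=0$, so $\av O_N=O(1)$ by \reff{eq.top}. Thus $\av O_j=O(1)$, and \reff{eq.n} gives
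\be
 \tau_\Lambda(x)=\frac{t\,Q_j}{g_j}\bigl[1+O(|g_j|)\bigr].
 \label{eq.tau}
\ee

To identify $Q_j$, average \reff{eq.tau} over the torus of side $\ell_N$, counting $x=0$ with $j=0$. The points with a given $j$ form a fraction $O(L^{-2(N-j)})$, and $Q_j/g_j=(Q_N/g_N)[1+O(4^{N-j}|g_N|)]$. So the average is $(tQ_N/g_N)[1+O(|g_N|)]$. It also equals $tJ_0(e^{V_0})/I_0(e^{V_0})$. By \reff{eq.IJ} and \reff{eq.top2}, we conclude that $Q_N=Y_N^{-1}[1+O(|g_N|)]$ for every $N$.

It remains to compute $Y_j$. By \reff{eq.regular},
\be
 \log(1+z_i)+\tfrac13\log(g_{i+1}/g_i)=(\tfrac13b_i-\alpha_i)\,g_i+O(|g_i|^2).
\ee
By \reff{eq.alpha} and \reff{eq.b}, the coefficients $\frac13b_i-\alpha_i$ have bounded partial sums. Summation by parts shows that the sum over $i\ge j$ converges and is $O(|g_j|+\sum_{i\ge j}|g_i|^2)$. This is $O(1/d)$ for $j=0$, and $O_t(1/j)$ for large $j$. Denoting the full sum by $-\log B(t)$, we obtain
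\be
 \tau_\Lambda(x)=B(t)\,(t/g_j)^{2/3}\bigl[1+O_t(1/j)\bigr].
\ee
The $w_i$ move in bounded steps and keep away from $[0,\infty)$, so the power is $(-t)^{2/3}(-w_j)^{2/3}$ with principal branches. Inserting \reff{eq.running} gives \reff{eq.B}, and (B) is proved.

\medskip

Several questions remain open. Our constant $W$ is large, so we do not reach the conjectured endpoint $t=-4$ of the massless phase, or the $c=-1$ theory expected there \cite{CJSSS,JS}. On the positive axis we obtain the expansion \reff{eq.C}, but not a mass gap. We have also identified only the first coefficient of the beta function. Finally, we expect the series in \reff{eq.C} to diverge, with a Borel singularity at $4\pi/3$ that reflects the inverse square of the predicted correlation length. A proof would require a lower bound on the coefficients $a_k$, which our estimates do not give.

\end{document}
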